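# Komlós–Major–Tusnády approximation for dependent and nonstationary empirical processes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the sequential empirical distribution function of $n$ observations in $\mathbb R^d$ with a Gaussian process of the same covariance. The error is a power of $\log n$ under independence, geometric absolute regularity or geometric physical dependence. It is $n^{1/p}$ times a power of $\log n$ when $\beta(k)=O(k^{1-p})$, for every $p>2$, and the exponent $1/p$ is optimal. No stationarity or nondegeneracy is needed. The best previous general bound was of order $n^{1/3}$, even for i.i.d. data. The proof rests on a dimension-free Gaussian coupling for sums of dependent vectors. As an application, we approximate the local linear quantile estimator simultaneously in time, quantile level and bandwidth.

## 1. Introduction

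Zhou and Wu [25] estimate the quantile curves of a nonstationary time series. They point out that simultaneous inference calls for a Gaussian approximation of weighted sums of indicators. To treat all times, levels and bandwidths at once, one must approximate the sequential empirical process
$$R(k,x)=\sum_{i\le k}\big(1\{X_i\le x\}-P(X_i\le x)\big),\qquad k\le n,\ x\in\mathbb R^d .$$
Here inequalities between vectors are coordinatewise. The process $R$ has size $\sqrt n$, and all errors below are on this unnormalised scale. We determine, up to logarithmic factors, how closely $R$ can be coupled with a Gaussian process.

Let $\beta(k)$ be the supremum over $j$ of the total variation distance between the joint law of $\big((X_i)_{i\le j},(X_i)_{i\ge j+k}\big)$ and the product of its two marginals. These are the coefficients of absolute regularity.

### Previous results

**Independent data.** For i.i.d. real observations, Komlós, Major and Tusnády [16] obtained the error $O(\log^2n)$. Tusnády [22] obtained $O(\log^2 n)$ for the uniform law on the square at the single time $k=n$. In higher dimensions the dyadic construction gives polynomial errors; see Massart [17] and the discussion in [9]. Beck's lower bound [2] is only $(\log n)^{(d-1)/2}$.

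**Dependent data.** For stationary real sequences under various dependence conditions, the error $\sqrt n(\log n)^{-c}$ was obtained in [4, 6], and $n^{1/2-c}$ with $c<1/22$ in [11].

The best general result I know is due to Dedecker, Merlevède and Rio [12]. For stationary sequences in $\mathbb R^d$ with $\beta(k)=O(k^{1-p})$ and $2<p\le3$, they obtain $n^{1/p}$ up to logarithms. Their bound $n^{1/3}$ was new even for independent data.

**Sums of vectors.** Yurinskii's Gaussian coupling has error $n^{1/3}$, and its higher-order versions require further matching moments [8]. Couplings with logarithmic error, such as [14, 23], lose a power of the dimension.

For scalar sums of general bounded mixing sequences, the rate $n^{1/p}$ is known for $p\le4$ [13]. Faster rates have required extra structure, such as a Bernoulli shift or a Markov representation [5, 10, 19].

### New results

For integers $1\le m\le n$ put
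$$\Delta(n,m)=\frac nm\sum_{k\ge1}\beta(km).$$
We also treat the causal models of [25], which need not be mixing.

**Condition (G).** We have $X_i=G_i(\dots,\zeta_{i-1},\zeta_i)$ with i.i.d. $\zeta_j$, and each coordinate of $X_i$ has a density bounded by $c_0$. For some $q>0$ and $\gamma\in(0,1)$,
$$E|X_i-X_i^{(k)}|^q\le c_0\gamma^k\quad\text{for all } i,k.$$
Here $X_i^{(k)}$ is obtained by replacing all $\zeta_j$ with $j\le i-k$ by independent copies.

All couplings are constructed on an extension of the probability space.

**Theorem 1.** Let $X_1,\dots,X_n$, $n\ge2$, be arbitrary random vectors in $\mathbb R^d$, and let $A>0$.

(a) For each $m\le n$ there is a centered Gaussian process $W$ with the covariance of $R$ such that
$$P\Big(\max_{k\le n}\sup_x|R(k,x)-W(k,x)|>Cm(\log n)^{d+17}\Big)\le C\Delta(n,m)+n^{-A},$$
where $C$ depends only on $d$ and $A$.

(b) Under (G), $W$ can be chosen so that the error is at most $C(\log n)^{d+18}$ with probability at least $1-n^{-A}$. Here $C$ also depends on $c_0,q,\gamma$.

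In particular, the error is $O((\log n)^{d+17})$ for independent observations with arbitrary laws.

**Theorem 2.** Let $(X_i)_{i\in\mathbb Z}$ be stationary in $\mathbb R^d$ with $\beta(k)=O(k^{1-p})$ for some $p>2$. There is a Kiefer process $\mathbb K$, that is, a centered Gaussian process with
$$E\,\mathbb K(k,x)\mathbb K(l,y)=\min(k,l)\sum_{j\in\mathbb Z}\operatorname{Cov}\big(1\{X_0\le x\},1\{X_j\le y\}\big),$$
such that almost surely
$$\max_{k\le n}\sup_x|R(k,x)-\mathbb K(k,x)|=O\big(n^{1/p}(\log n)^{d+18}\big).$$
If $\beta(k)$ decays geometrically, the bound can be replaced by $O((\log n)^{d+19})$.

The exponent $1/p$ is optimal for every $p>2$ (Section 7). Integrating over $x$ gives the same rates for the partial sums of every bounded real stationary sequence with these mixing rates.

Both theorems follow from the next one, which does not involve the dimension or the spectrum of the covariance.

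**Theorem 3.** Let $\xi_1,\dots,\xi_n$ be centered random vectors in a Euclidean space, with $|\xi_i|\le1$ and mixing coefficients $\beta(k)$. Put $S=\sum_i\xi_i$. Let $\Theta$ be a finite nonempty subset of the unit ball, $m\le n$, and $L\ge\log(3n|\Theta|)$. There is $Z\sim N(0,\operatorname{Cov}S)$ with
$$P\Big(\max_{\theta\in\Theta}|\langle\theta,S-Z\rangle|>CmL^{16}\Big)\le C\Delta(n,m)+e^{-L},$$
where $C$ is an absolute constant.

Theorem 4, in Section 6, applies these results to quantile curves. I have not optimised the powers of $\log n$. For i.i.d. real data, [16] remains sharper.

### Method

Smoothing followed by Strassen's theorem is the scheme of Yurinskii's coupling. Expansions like that of Section 2 go back to Tikhomirov [21] and Barbour [1]. Hermite velocity fields along a Gaussian interpolation are used by Bonis [7] and Fang and Koike [15]. The dyadic factorisation in Section 5 is standard in discrepancy theory [18].

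There are two new ingredients.

1. We bound the Hilbert–Schmidt norms of cumulant tensors in terms of the true covariance, however degenerate it is. The proof repeatedly halves the dimension.
2. A cumulant tensor is symmetric, so any of its indices can serve as the direction of transport. We always choose the index of smallest variance.

## 2. A cumulant expansion

### Reductions and notation

In proving Theorem 3 we may project onto the span of $\Theta$, since the remaining components of $Z$ can be drawn afterwards from their conditional law. So we work in $\mathbb R^N$ with $N\le|\Theta|$, and $\|x\|_\Theta=\max_{\theta\in\Theta}|\langle\theta,x\rangle|$ is a norm.

Let $K=\lceil C_0L\rceil$, where $C_0$ is a sufficiently large absolute constant. In Sections 2–4, the constants $C$ and those in $O(\cdot)$ are absolute and do not depend on $C_0$. Put
$$\varepsilon=2^{-K}+\sum_{k\ge2}\beta(k),\qquad\delta=n\varepsilon .$$
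It suffices to construct $Z$ with
$$P\big(\|S-Z\|_\Theta>2K^{16}\big)\le C\delta. \tag{1}$$
Indeed, apply (1) to the sums over consecutive blocks of length $m$, divided by $m$. There are at most $\min(n,2n/m)$ blocks, and their $k$th mixing coefficient is at most $\beta((k-1)m)$. For them $\delta\le2\Delta(n,m)+n2^{-K}$, which gives Theorem 3.

We may assume $\delta\le1$. Write
$$\Sigma=\operatorname{Cov}S,\qquad \sigma(v)=\langle v,\Sigma v\rangle^{1/2},\qquad S_J=\sum_{j\in J}\xi_j.$$

For a tensor $T$, let $|T|$ be its Hilbert–Schmidt norm and $T[\theta]$ the contraction of its first index with $\theta$. Let $\|T\|_*$ be the nuclear norm, whose unit ball is the convex hull of the tensor products of unit vectors. For a function $h$, let $\|\nabla^lh\|$ be the supremum of $|\nabla^lh(x)[v_1,\dots,v_l]|$ over $x$ and unit vectors $v_j$. Then $|\langle T,\nabla^lh(x)\rangle|\le\|T\|_*\|\nabla^lh\|$.

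The joint cumulant is the following sum over partitions $\pi$ of $\{0,\dots,k\}$, with the tensor factors kept in their original order:
$$\kappa(Y_0,\dots,Y_k)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\bigotimes_{B\in\pi}E\bigotimes_{l\in B}Y_l .$$
Call a tuple of indices *connected* if its entries form an interval of integers. Since $\sum_\pi|\pi|!\le2^k(k+1)!\le4^kk!$,
$$\frac1{k!}\|\kappa(\xi_{j_0},\dots,\xi_{j_k})\|_*\le\begin{cases}4^k&\text{always},\\2\varepsilon4^k&\text{if the tuple is not connected.}\end{cases}\tag{2}$$
For the second bound, make the two sides of a gap independent. The cumulant then vanishes, while each moment changes by at most $2\beta(2)$ in nuclear norm.

For an interval $J\subset[1,n]$ and $1\le k\le K$, define
$$T_k^J=\frac1{k!}\sum\kappa(\xi_i,\xi_{j_1},\dots,\xi_{j_k}),$$
where the sum is over connected tuples with $i\in[1,n]$ and $j_1,\dots,j_k\in J$. Put $T_k=T_k^{[1,n]}$. This tensor is symmetric in all $k+1$ indices. We have
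$$\|T_k^J\|_*\le3|J|(12K)^k,\qquad\|T_1-\Sigma\|_*\le4\delta.\tag{3}$$

**Lemma 5.** Let $\Lambda=24K$. If $h:\mathbb R^N\to\mathbb R^N$ is smooth and $\|\nabla^lh\|\le\Lambda^{-l}$ for $0\le l\le2K$, then
$$E\langle S,h(S_J)\rangle=\sum_{k=1}^K\langle T_k^J,E\nabla^kh(S_J)\rangle+O(|J|\varepsilon).$$

*Proof.* If $i$ is at distance $k\ge2$ from $J$, then $|E\langle\xi_i,h(S_J)\rangle|\le2\beta(k)$. These indices contribute at most $4\varepsilon$ in total, and they do not occur in the tensors $T^J_k$.

Fix one of the at most $3|J|$ other indices $i$. Put $Y=\xi_i$. Let $x_j=\xi_j$ for $j\in J$ and $x_j=0$ otherwise, and set $V=\sum_{|j-i|\le K}x_j$. Thus $|V|\le b:=3K$.

*Step 1: deconvolution.* As a formal power series, write
$$1/Ee^{\langle z,V\rangle}=\sum_k\langle q_k,z^{\otimes k}\rangle.$$
Expanding the reciprocal as a geometric series gives $\|q_k\|_*\le(2b)^k$. Define $\tilde h=\sum_{k=0}^K\nabla^kh[q_k]$. Then $\|\nabla^l\tilde h\|\le2\Lambda^{-l}$ for $l\le K$.

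In $\tilde h(x+V)$, expand the $k$th term about $x$ to order $K-k$. The total remainder is at most
$$\sum_{k=0}^K(2b)^k\frac{b^{K+1-k}}{(K+1-k)!}\Lambda^{-K-1}\le2^{-K}.$$
After taking expectations, the retained terms multiply as the corresponding power series do. Moreover,
$$\frac{EYe^{\langle z,V\rangle}}{Ee^{\langle z,V\rangle}}=\sum_{k\ge1}\frac1{k!}\kappa(Y,V,\dots,V)[\,\cdot\,,z,\dots,z],$$
with $k$ copies of $V$ in the $k$th term. Hence, uniformly in $x$,
$$\begin{aligned}E\tilde h(x+V)&=h(x)+O(2^{-K}),\\E\langle Y,\tilde h(x+V)\rangle&=\sum_{k=1}^K\frac1{k!}\langle\kappa(Y,V,\dots,V),\nabla^kh(x)\rangle+O(2^{-K}).\end{aligned}\tag{4}$$

*Step 2: exchanging two copies.* Let primes denote an independent copy of the whole sequence. We claim that
$$E\langle Y-Y',\tilde h(S_J+V')\rangle=O(\varepsilon).\tag{5}$$
For $0\le r\le K$ put $y_r=\sum_{|j-i|=r}(x_j+x_j')$, so that $|y_r|\le4$. Put
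$$U_r=S_J-V+y_{r+1}+\dots+y_K.$$
With $D_yf=f(\cdot+y)-f$, telescoping gives
$$\tilde h(S_J+V')=\sum_{r=1}^KD_{y_1}\cdots D_{y_{r-1}}\tilde h(y_0+U_r)+D_{y_1}\cdots D_{y_K}\tilde h(y_0+U_K).$$
The $r$th summand is bounded by $C2^{-r}$, and the last term by $C2^{-K}$.

The $r$th summand involves the inner variables $(\xi_j,\xi_j')_{|j-i|<r}$ and, through $U_r$ only, the outer variables $(\xi_j,\xi_j')_{|j-i|>r}$. Their joint law is within $6\beta(2)$ of the product law in total variation. Indeed, in each copy, cutting at both gaps costs $2\beta(2)$, and rejoining the left and right parts costs $\beta(2)$.

Under the product law we may exchange the two copies of the inner variables. This fixes $y_0,\dots,y_{r-1}$ and changes the sign of $Y-Y'$, so the expectation is zero. Under the true law it is therefore $O(2^{-r}\varepsilon)$. Summing over $r$ proves (5).

Since $(Y',V')$ is independent of $(Y,S_J)$, (4) and (5) give
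$$E\langle Y,h(S_J)\rangle=\sum_{k=1}^K\frac1{k!}\langle\kappa(Y,V,\dots,V),E\nabla^kh(S_J)\rangle+O(\varepsilon).$$
Expand the cumulants multilinearly. Every connected tuple of $T_k^J$ with first index $i$ appears, because its diameter is at most $K$. By (2), the other tuples contribute at most $\sum_k2\varepsilon(12K/\Lambda)^k\le2\varepsilon$. Summing over $i$ completes the proof. ∎

## 3. A dimension-free bound on the cumulants

We identify a subspace with its orthogonal projection. For a standard Gaussian vector $g$ with density $\phi$, let $\mathrm{He}_k=(-1)^k\nabla^k\phi/\phi$ be the Hermite tensor. For symmetric $k$-tensors $M,M'$,
$$E\langle M,\mathrm{He}_k(g)\rangle\langle M',\mathrm{He}_k(g)\rangle=E\langle M,\mathrm{He}_k(g)\rangle\langle M',g^{\otimes k}\rangle=k!\langle M,M'\rangle.\tag{6}$$

**Proposition 6.** Let $s\ge1$, and let $Q$ be a subspace on which $\sigma(v)\le s|v|$. For all $\theta\in\mathbb R^N$ with $|\theta|\le1$ and all $2\le k\le K$,
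$$|Q^{\otimes k}T_k[\theta]|\le K^{5k}(1+\sigma(\theta))\,s .$$

*Proof.* Assume $Q\neq0$. We shall find $Q'\subset Q$ with $\dim Q'\le\frac12\dim Q$ such that
$$M:=(Q^{\otimes k}-Q'^{\otimes k})T_k[\theta]\quad\text{satisfies}\quad|M|\le CK^{4k}(1+\sigma(\theta))s.\tag{7}$$
After at most $1+\log_2N\le K$ repetitions the subspace is zero. The proposition then follows from $CK^{4k+1}\le K^{5k}$.

*Step 1: blocks adapted to $Q$.* Partition $[1,n]$ from left to right into intervals $I_1,\dots,I_r$. Close an interval $I$ as soon as $E|QS_I|^2\ge K^2$; the last interval may be incomplete. Then $E|QS_{I_a}|^2\le(K+1)^2$ for all $a$, and $|I_a|\ge K$ for $a<r$.

Put $w_0=\sum_aE|QS_{I_a}|^2$, so that $(r-1)K^2\le w_0$. In the expansion of $E|QS|^2$, adjacent indices in different blocks contribute at most $2(r-1)$ in absolute value. Nonadjacent indices contribute at most $4\delta$. Thus
$$w_0\le s^2\dim Q+2(r-1)+4,$$
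and so $w_0\le10s^2\dim Q$.

Let $\mathcal J$ be the following list of signed intervals, where $I_0=I_{r+1}=\emptyset$:

- $I_a\cup I_{a+1}$ for $0\le a\le r$, with sign $+$;
- $I_a$ for $1\le a\le r$, with sign $-$.

A set of diameter at most $K$ meets either one block or two consecutive blocks. In both cases the signed number of members of $\mathcal J$ containing it is $1$. Therefore
$$T_l=\sum_{J\in\mathcal J}\pm T_l^J\quad(l\le K),\qquad\sum_{J\in\mathcal J}|J|=3n.\tag{8}$$

Let $\Sigma_J=\operatorname{Cov}(QS_J)$ and $B=\sum_{J\in\mathcal J}\Sigma_J$. Then
$$\operatorname{tr}\Sigma_J\le16K^2,\qquad \operatorname{tr}B\le5w_0\le50s^2\dim Q.$$
Let $Q'$ be spanned by the eigenvectors of $B$ with eigenvalue above $100s^2$, and let $H$ be its orthogonal complement in $Q$. Then $\dim Q'\le\frac12\dim Q$, and
$$\sum_{J\in\mathcal J}\langle v,\Sigma_Jv\rangle\le100s^2|v|^2\qquad(v\in H).\tag{9}$$

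*Step 2: bounded test functions.* Assume $M\ne0$. Let $g$ be standard Gaussian in $Q$, independent of the data, and put
$$\psi(g)=\frac{\langle M,\mathrm{He}_k(g)\rangle}{\sqrt{k!}\,|M|}.$$
Then $E\psi^2=1$. Also $E[\psi\mid Q'g]=0$, because $Q'^{\otimes k}M=0$.

Fix a smooth $\omega:\mathbb C\to\mathbb C$, bounded and with bounded gradient, such that $\omega(z)=1/z$ for $|z|\ge\frac12$. For real $\tau$ with $|\tau|\le K^{-2}$, define
$$\varphi_J(u)=Ee^{\mathrm i\tau\langle u,S_J\rangle},\qquad h_J(x)=E_g\big[\psi(g)\,\omega(\varphi_J(g))\,e^{\mathrm i\tau\langle g,x\rangle}\big].$$
By the Cauchy–Schwarz and Hölder inequalities,
$$\|\nabla^lh_J\|\le C(|\tau|\sqrt l)^l\le C\Lambda^{-l}\qquad(l\le2K).$$

Let $P_J(z)=\sum_{l=1}^K\langle T_l^J[\theta],z^{\otimes l}\rangle$, extended as a polynomial to complex $z$, and let $P=\sum_{J\in\mathcal J}\pm P_J$. Apply Lemma 5 to constant multiples of $\theta\operatorname{Re}h_J$ and $\theta\operatorname{Im}h_J$. This gives
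$$E[\langle\theta,S\rangle h_J(S_J)]=E_g\big[\psi\,\omega(\varphi_J)\varphi_J\,P_J(\mathrm i\tau g)\big]+O(|J|\varepsilon).\tag{10}$$

We next remove the factor $\omega(\varphi_J)\varphi_J$. It is bounded, and it equals $1$ unless $|\varphi_J|<\frac12$. Since $|1-\varphi_J(g)|\le\frac12\tau^2\langle g,\Sigma_Jg\rangle$, the exceptional event implies $\langle g,\Sigma_Jg\rangle>K^4$. Jensen's inequality gives
$$E\exp\big(\langle g,\Sigma_Jg\rangle/(64K^2)\big)\le\sqrt2.$$
So the exceptional event has probability at most $\sqrt2e^{-K^2/64}\le2^{-4K}$. By (3),
$$\|P_J(\mathrm i\tau g)\|_{L^4}\le3|J|\sum_{l=1}^K\big(12K\cdot K^{-2}\cdot2\sqrt K\big)^l\le3|J|.$$
By Hölder's inequality, removing the factor changes (10) by $O(|J|2^{-K})$.

Now sum over $\mathcal J$ using (8). Since $\langle\theta,S\rangle$ is centered, Cauchy–Schwarz gives
$$|E_g[\psi P(\mathrm i\tau g)]|\le C\delta+\sigma(\theta)\operatorname{Var}\Big(\sum_{J\in\mathcal J}\pm h_J(S_J)\Big)^{1/2}.\tag{11}$$

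*Step 3: the variance.* Each $J\in\mathcal J$ is within distance $1$ of at most nine members of $\mathcal J$. At each larger distance there are at most four members. The functions $h_J$ are bounded, so the variance in (11) is at most
$$C\sum_{J\in\mathcal J}E|h_J(S_J)|^2+C\delta .$$

Write $\psi=\sum_{j\ge1}\psi_j$, where $\psi_j$ has Hermite degree $j$ in the coordinates of $H$. There is no term $j=0$, because $E[\psi\mid Q'g]=0$. The $H$-valued field $w=\sum_jj^{-1}\nabla_H\psi_j$ satisfies
$$E|w|^2=\sum_jj^{-1}E\psi_j^2\le1.$$
Gaussian integration by parts gives $E[\psi F]=E[\partial_wF]$ for every smooth bounded $F$ with bounded gradient.

Apply this to $F(g)=\omega(\varphi_J(g))e^{\mathrm i\tau\langle g,x\rangle}$. We get
$$|h_J(x)|\le CE_g\big[|\langle w,x\rangle|+\langle w,\Sigma_Jw\rangle^{1/2}\big].$$
Hence $E|h_J(S_J)|^2\le CE_g\langle w,\Sigma_Jw\rangle$. By (9), the sum over $J$ is at most $Cs^2$. Thus (11) yields
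$$|E_g[\psi P(\mathrm i\tau g)]|\le C(1+\sigma(\theta))s\qquad(|\tau|\le K^{-2}).\tag{12}$$

*Step 4: extracting a coefficient.* The expectation in (12) is a polynomial in $\tau$ of degree at most $K$. By (6) and (8), its coefficient of $\tau^k$ is $\mathrm i^k\sqrt{k!}\,|M|$.

By A. A. Markov's inequality, differentiation increases the supremum on $[-a,a]$ of a polynomial of degree at most $K$ by a factor of at most $K^2/a$. Applying this $k$ times with $a=K^{-2}$ proves (7). ∎

## 4. Proof of Theorem 3

Let $G$ be standard Gaussian in $\mathbb R^N$, independent of $S$. Put
$$\lambda=K^8,\qquad\Gamma_t=t\Sigma+\lambda^2I,\qquad Y_t=\sqrt{1-t}\,S+\Gamma_t^{1/2}G\qquad(0\le t\le1).$$

**Lemma 7.** There are random vectors $v_t$, $0<t<1$, with
$$\|\langle\theta,v_t\rangle\|_{L^K}\le\frac{8K^{15}}{t+n^{-2}}\qquad(|\theta|\le1),\tag{13}$$
such that every Lipschitz $f:\mathbb R^N\to[0,1]$ satisfies
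$$\frac d{dt}Ef(Y_t)=E\langle v_t,\nabla f(Y_t)\rangle+O\Big(\frac\delta{\sqrt{1-t}}\Big).$$

*Proof.* Put $a=\sqrt{1-t}$ and $u(x)=Ef(x+\Gamma_t^{1/2}G)$. By the heat equation,
$$\frac d{dt}Ef(Y_t)=\frac12\langle\Sigma,E\nabla^2u(aS)\rangle-\frac1{2a}E\langle S,\nabla u(aS)\rangle .$$
Split the $N(0,\lambda^2I)$ part of the noise into $l$ independent equal parts, and put one derivative on each density. This shows $\|\nabla^lu\|\le(\sqrt l/\lambda)^l$. So Lemma 5 applies to $h(x)=\nabla u(ax)$.

By (3), the term $k=1$ of that lemma cancels the covariance term up to $O(\delta)$. We obtain
$$\frac d{dt}Ef(Y_t)=-\frac12\sum_{k=2}^Ka^{k-1}\langle T_k,E\nabla^{k+1}u(aS)\rangle+O(\delta/a).\tag{14}$$

Let $\Pi_0$ be the spectral projection of $\Sigma^{1/2}$ for $[0,1]$. For $\ell\ge1$, let $\Pi_\ell$ be the one for $(2^{\ell-1},2^\ell]$. Since $\Sigma\preceq n^2I$, at most $K$ of these are nonzero, and $\Gamma_t\succeq(t+n^{-2})\Sigma$. Consequently, for all $\ell\ge 0$,
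$$\|\Gamma_t^{-1/2}\Pi_\ell\|_{\rm op}\le\min\big\{\lambda^{-1},\ 2^{1-\ell}(t+n^{-2})^{-1/2}\big\}.\tag{15}$$

Expand $T_k$ into at most $K^{k+1}$ pieces
$$U=(\Pi_{\ell_0}\otimes\dots\otimes\Pi_{\ell_k})T_k.$$
Both $T_k$ and $\nabla^{k+1}u$ are symmetric. We may therefore rearrange the levels in each piece so that $\ell_0\le\ell_1\le\dots\le\ell_k$, without changing its contribution to (14).

For such a piece, integrate by parts in the last $k$ indices:
$$\langle U,E\nabla^{k+1}u(aS)\rangle=E\langle v_U,\nabla f(Y_t)\rangle,$$
where
$$\langle\theta,v_U\rangle=\big\langle(\Gamma_t^{-1/2})^{\otimes k}U[\theta],\mathrm{He}_k(G)\big\rangle .$$

Apply Proposition 6 to the vector $\Pi_{\ell_0}\theta$, with $Q=\sum_{\ell\le\ell_k}\Pi_\ell$ and $s=2^{\ell_k}$. It gives
$$|U[\theta]|\le2K^{5k}2^{\ell_0}2^{\ell_k}.$$
Use the second bound of (15) at the levels $\ell_1$ and $\ell_k$, and the first bound at the other $k-2$ levels. Since $\ell_0\le\ell_1$,
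$$|(\Gamma_t^{-1/2})^{\otimes k}U[\theta]|\le\frac{8K^{5k}\lambda^{2-k}}{t+n^{-2}} .$$

Gaussian hypercontractivity and (6) give, for every $k$-tensor $M$,
$$\|\langle M,\mathrm{He}_k(G)\rangle\|_{L^K}\le K^{k/2}\sqrt{k!}\,|M|\le K^k|M|.$$
Put $v_t=-\frac12\sum_{k=2}^Ka^{k-1}\sum_Uv_U$, counting the rearranged pieces with multiplicity. Then
$$(t+n^{-2})\|\langle\theta,v_t\rangle\|_{L^K}\le4\sum_{k\ge2}K^{7k+1}\lambda^{2-k}\le8K^{15}.\qquad∎$$

We now prove (1). Define
$$\rho(t)=8eK^{15}\int_0^t\frac{dy}{y+n^{-2}}.$$
For $C_0$ large, $\rho(1)\le K^{16}$. Since $(x-1)_+\le x^K$ for $x\ge0$, (13) gives
$$E\big(\|v_t\|_\Theta-\rho'(t)\big)_+\le\rho'(t)|\Theta|e^{-K}.$$

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[1,\infty)$ and $|\chi'|\le2$. For a nonempty closed set $F$, put
$$f_t(x)=\chi\big(\operatorname{dist}(x,F)-\rho(t)\big),$$
where distance is measured in $\|\cdot\|_\Theta$. For almost every $x$ and all $v$,
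$$\partial_tf_t(x)+\langle v,\nabla f_t(x)\rangle\ge-2\big(\|v\|_\Theta-\rho'(t)\big)_+.$$
As $Y_t$ has a density, Lemma 7 implies
$$\frac d{dt}Ef_t(Y_t)\ge-2\rho'(t)|\Theta|e^{-K}-\frac{C\delta}{\sqrt{1-t}}.$$
For $C_0$ large, $2K^{16}|\Theta|e^{-K}\le2^{-K}\le\delta$. Integrating over $t$ gives
$$P(Y_0\in F)\le P\big(\operatorname{dist}(Y_1,F)\le K^{16}+1\big)+C\delta .$$

Now $Y_0=S+\lambda G$, and $Y_1$ has the law of $Z+\lambda G$ with $Z\sim N(0,\Sigma)$ independent of $G$. Also $P(\|G\|_\Theta>K)\le2|\Theta|e^{-K^2/2}\le\delta$. Applying the last display to the closed $\lambda K$-neighbourhood of $F$, we find
$$P(S\in F)\le P\big(\operatorname{dist}(Z,F)\le2K^{16}\big)+C\delta\qquad\text{for all closed }F.$$
By Strassen's theorem [20], this is equivalent to the existence of a coupling satisfying (1). Theorem 3 is proved. ∎

## 5. Empirical processes

### Proof of Theorem 1

*Discretisation.* Let $\mathcal O$ consist of the products $O=O_1\times\dots\times O_d$ of lower half-lines, each open, closed, empty or equal to $\mathbb R$. Define $R(k,O)$ using $1\{X_i\in O\}$. Let $\mu_c$ be the average over $i$ of the laws of the $c$th coordinate of $X_i$, and put
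$$\varrho(O,O')=\sum_{c=1}^d\mu_c(O_c\triangle O_c').$$
Then
$$\sum_iP(X_i\in O\triangle O')\le n\varrho(O,O'),\qquad\operatorname{Var}\big(R(k,O)-R(k,O')\big)\le n^2\varrho(O,O').\tag{16}$$
The covering numbers of $(\mathcal O,\varrho)$ at radius $u\le 1$ are at most $Cu^{-d}$. By Dudley's entropy theorem, the Gaussian process with the covariance of $R$ has a version with uniformly $\varrho$-continuous paths.

Let $\eta=n^{-2}$. In coordinate $c$, take $\emptyset$, $\mathbb R$, and the open and closed half-lines ending at the $j\eta$-quantiles of $\mu_c$, $0<j\eta<1$. They form a chain of at most $C/\eta$ sets. Call their products *grid sets*. Every $O\in\mathcal O$ satisfies $O^-\subset O\subset O^+$ for some grid sets with $\varrho(O^-,O^+)\le d\eta$.

*Factorisation.* For $1\le i,j\le D$, define vectors indexed by the dyadic intervals of $[1,2^{\lceil\log_2D\rceil}]$. Let $a(i)$ be the indicator vector of the intervals containing $i$. Let $b(j)$ be that of the intervals in the binary decomposition of $[1,j]$. Then
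$$\langle a(i),b(j)\rangle=1\{i\le j\},\qquad|a(i)|^2,\ |b(j)|^2\le2+\log_2D .$$

Let the *rank* $r_c(x)$ be the index of the first member of the $c$th chain that contains $x_c$. For a grid set $O$ with indices $j_1,\dots,j_d$, put
$$\Phi(x)=\bigotimes_ca(r_c(x)),\qquad\xi_i=a(i)\otimes\big(\Phi(X_i)-E\Phi(X_i)\big),\qquad\theta_{k,O}=b(k)\otimes\bigotimes_cb(j_c).$$
Then $R(k,O)=\langle\theta_{k,O},\sum_i\xi_i\rangle$. Both $|\xi_i|$ and $|\theta_{k,O}|$ are at most $C(\log n)^{(d+1)/2}$, and there are polynomially many pairs $(k,O)$.

After rescaling, Theorem 3 with $L=C\log n$ gives the bound in (a) on the grid, with $n^{-A-1}$ in place of $n^{-A}$. Extend the Gaussian vector to the whole process $W$ using its conditional law.

*Removing the grid.* By (16), Dudley's bound, Gaussian concentration and a union bound, the following holds with probability at least $1-n^{-A-1}$. For every $k$, the oscillation of $W(k,\cdot)$ on every bracket $[O^-,O^+]$ is at most $C\sqrt{\log n}$. By monotonicity and (16),
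$$R(k,O^-)-nd\eta\le R(k,O)\le R(k,O^+)+nd\eta .$$
These two facts extend the estimate to all $O$, proving (a).

*Part (b).* The vectors $\xi_i$ depend only on the ranks of $X_i$, so only the mixing coefficients of the rank sequence matter. For any $u>0$, the ranks of $X_i$ and $X_i^{(k)}$ differ with probability at most
$$c_0\gamma^ku^{-q}+Cn^2u.$$
Take $u=\gamma^{k/(q+1)}$. Resampling all innovations up to time $j$ produces a copy of the future that is independent of the past. A union bound over $i\ge j+k$ therefore shows that the rank sequence has
$$\beta(k)\le Cn^3\gamma^{k/(q+1)}.$$
Now take $m=\lceil C\log n\rceil$. Bounded values of $n$ are covered by enlarging the constant. ∎

### Proof of Theorem 2

We first show that Theorem 1(a) holds with $W$ replaced by a Kiefer process, with constants that may depend on the mixing bound. We may assume $\Delta(n,m)\le1$.

With $\beta(0)=1$ and $\varrho=\varrho(O,O')$, the Kiefer process indexed by $\mathcal O$ satisfies
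$$\operatorname{Var}\big(\mathbb K(k,O)-\mathbb K(k,O')\big)\le Cn\sum_{j\ge0}\min(\varrho,\beta(j))\le Cn\varrho^{(p-2)/(p-1)}.$$
So the continuity and oscillation arguments above apply with $\eta=n^{-c}$ for a large $c=c(p)$. It remains to compare the two covariances on the grid.

Set $a(i)=0$ for $i\notin[1,n]$, and put
$$A_j=\sum_ia(i)a(i+j)^\top,\qquad V_j=\operatorname{Cov}(\Phi(X_0),\Phi(X_j)).$$
The covariance of $\sum_i\xi_i$ is $\Sigma=\sum_jA_j\otimes V_j$. The Kiefer process corresponds to $\tilde\Sigma=A_0\otimes\sum_jV_j$. We have $\|V_j\|_{\rm op}\le C(\log n)^d\beta(|j|)$.

Let $I,I'$ be nonempty intersections of dyadic intervals with $[1,n]$. The $(I,I')$ entry of $A_j$ is $|(I+j)\cap I'|$. That of $A_{j+1}-A_j$ is therefore
$$1\{\max I+j+1\in I'\}-1\{\min I+j\in I'\}.$$
Its absolute row sums are $O(\log n)$, and by symmetry so are its column sums. Also $A_j=0$ for $|j|\ge n$. By Schur's test, $\|A_j-A_0\|_{\rm op}\le C\min(|j|,n)\log n$. Moreover,
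$$\sum_{j\ge1}\min(j,n)\beta(j)\le m^2+nm\sum_{k\ge1}\beta(km)\le2m^2 .$$
The square-root inequality for positive semidefinite matrices now gives
$$\|\Sigma^{1/2}-\tilde\Sigma^{1/2}\|_{\rm op}\le\|\Sigma-\tilde\Sigma\|_{\rm op}^{1/2}\le Cm(\log n)^{(d+1)/2}.$$
Couple the two Gaussian vectors as $\Sigma^{1/2}G$ and $\tilde\Sigma^{1/2}G$. Outside probability $n^{-A}$, this adds at most $Cm(\log n)^{d+3/2}$ to the error on the grid. This proves the finite-sample statement.

For the almost sure statement, put $m_j=\lceil j2^{j/p}\rceil$, or $m_j=\lceil Cj\rceil$ in the geometric case. Then $\sum_j\Delta(2^j,m_j)<\infty$. For large $j$, delete the first $m_j$ indices from the block $(2^j,2^{j+1}]$.

Berbee's lemma [3] provides mutually independent copies of the trimmed blocks. The $j$th copy differs from the original with probability at most $\beta(m_j)\le\Delta(2^j,m_j)$. Couple each copy with Kiefer increments by the finite-sample statement, using independent randomisation for different blocks. At all remaining indices use further independent Kiefer increments. Together these form a Kiefer process.

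The supremum norm of a single Kiefer increment has Gaussian tails. Hence the deleted indices of block $j$ contribute $O(m_j\sqrt j)$ almost surely. By the Borel–Cantelli lemma, the maximal error accumulated within block $j$ is almost surely $O(m_jj^{d+17})$. Summing over $j\le\log_2n$ proves both assertions. ∎

## 6. Quantile curves

Consider the model $X_i=G(i/n;\dots,\zeta_{i-1},\zeta_i)\in\mathbb R$ of [25]. Let $F(t,\cdot)$, $f(t,\cdot)$ and $Q_\alpha(t)$ be the distribution function, density and $\alpha$-quantile at time $t$. Let $\mathcal K$ be a symmetric probability density supported on $[-1,1]$ and $C^1$ there.

Put $\psi_\alpha(x)=\alpha-1\{x\le0\}$ and $\mathcal K_i=\mathcal K((i/n-t)/b)$. The local linear estimator $\hat Q_{\alpha,b}(t)$ is the intercept $u_0$ of any minimiser of
$$\sum_i\mathcal K_i\,\rho_\alpha\big(X_i-u_0-u_1(i/n-t)\big),\qquad\rho_\alpha(x)=x\psi_\alpha(x).$$

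Zhou [24] developed simultaneous inference for a fixed level and a given bandwidth sequence. The next theorem uses a single Gaussian array for all levels, times and bandwidths, down to windows of polylogarithmic length.

**Theorem 4.** Assume (G) uniformly in $n$, and let $f$ be Lipschitz on $[0,1]\times\mathbb R$. Let $\mathcal A\subset(0,1)$ be compact. Assume that $Q_\alpha$ is bounded in $C^2[0,1]$, and $f(t,Q_\alpha(t))$ is bounded away from zero, uniformly over $\alpha\in\mathcal A$ and $t\in[0,1]$. Put $e_i(\alpha)=\psi_\alpha(X_i-Q_\alpha(i/n))$.

For each $A>0$ there are $C,b_0>0$ with the following property. For large $n$ there is a centered Gaussian array $Z_i(\alpha)$, with the covariance of $e_i(\alpha)$, such that with probability at least $1-n^{-A}$,
$$\sup_{0<\alpha<1}\max_{k\le n}\Big|\sum_{i\le k}\big(e_i(\alpha)-Z_i(\alpha)\big)\Big|\le C\log^{19}n,\tag{17}$$
and, for all $\alpha\in\mathcal A$, $b\in[n^{-1}\log^3n,b_0]$ and $t\in[b,1-b]$,
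$$\Big|\hat Q_{\alpha,b}(t)-Q_\alpha(t)-\frac{\sum_i\mathcal K_iZ_i(\alpha)}{nb\,f(t,Q_\alpha(t))}\Big|\le C\Big(b^2+\frac{\log^{3/2}n}{(nb)^{3/4}}+\frac{\log^{19}n}{nb}\Big).\tag{18}$$

The right side of (18) is $o((nb\log n)^{-1/2})$, the accuracy needed for simultaneous bands, whenever $nb\ge\log^{40}n$ and $nb^5\log n\to0$.

*Proof.* The variables $U_i=F(i/n,X_i)$ are uniform and satisfy (G). Almost surely, $e_i(\alpha)=\alpha-1\{U_i\le\alpha\}$ for all $\alpha$. So (17) follows from Theorem 1(b).

For (18) we need a deviation bound. Call $(y_i)$ a *curve* if it has one of two forms:

- $y_i=Q_\alpha(i/n)$ with $\alpha\in[0,1]$, where $Q_0=-\infty$ and $Q_1=\infty$;
- $y_i=c+c'i/n$ with $|c|,|c'|\le n^2$.

For two curves and an interval $I$, put $D_i=1\{X_i\le y_i\}-1\{X_i\le y_i'\}$ and $V=\sum_{i\in I}E|D_i|$. We claim that with probability at least $1-n^{-A-1}$, for all such choices,
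$$\Big|\sum_{i\in I}(D_i-ED_i)\Big|\le C\big(\sqrt V\log n+\log^2n\big).\tag{19}$$

By monotonicity it suffices to treat $\alpha,c,c'\in n^{-1}\mathbb Z$, since rounding changes the means and $V$ by $O(1)$. This leaves polynomially many cases. Replace each $X_i$ by $X_i^{(m)}$, with $m=\lceil C\log n\rceil$ and fresh independent copies for each $i$. As in the proof of Theorem 1(b), no indicator changes outside probability $n^{-A-2}$. The new variables have the same marginal laws and are independent within each residue class modulo $m$. Bernstein's inequality in each class, followed by Cauchy–Schwarz over the classes, proves (19).

Now put $\nu=nb$, $f_0=f(t,Q_\alpha(t))$, $z_i=(1,(i/n-t)/b)$ and $\mu=\operatorname{diag}(1,\int u^2\mathcal K(u)\,du)$. Define
$$\Psi(\vartheta)=\sum_i\mathcal K_iz_i\,\psi_\alpha\big(X_i-Q_\alpha(t)-(i/n-t)Q_\alpha'(t)-\langle\vartheta,z_i\rangle\big),\qquad\Psi^\circ=\sum_i\mathcal K_iz_ie_i(\alpha).$$
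The weights $\mathcal K_iz_i$ have bounded total variation. Suppose $|\vartheta|\le r$ and $b^2\le r\le1$. Summation by parts and (19) give
$$|\Psi^\circ|\le C\sqrt\nu\log n,\qquad|\Psi(\vartheta)-\Psi^\circ-E\Psi(\vartheta)|\le C\big(\sqrt{\nu r}\log n+\log^2n\big).$$
Taylor's formula and $\sum_i\mathcal K_iz_iz_i^\top=\nu\mu+O(1)$ give
$$E\Psi(\vartheta)=-\nu f_0\mu\vartheta+O\big(\nu(b^2+r^2)+1\big).$$

Let $\vartheta^*=(\nu f_0\mu)^{-1}\Psi^\circ$, so that $|\vartheta^*|\le C_1\nu^{-1/2}\log n$. Choose
$$r=b^{4/3}+2C_1\nu^{-1/2}\log n,\qquad\eta=b^2+\nu^{-3/4}\log^{3/2}n.$$
Young's inequality gives $b^{2/3}\nu^{-1/2}\log n\le\eta$. Therefore
$$\Psi(\vartheta)=-\nu f_0\mu(\vartheta-\vartheta^*)+O(\nu\eta)\qquad(|\vartheta|\le r).$$

Take $C_2$ large, and then $b_0$ small and $n$ large. The circle $|\vartheta-\vartheta^*|=C_2\eta$ lies in $\{|\vartheta|\le r\}$, and $\langle\vartheta-\vartheta^*,-\Psi(\vartheta)\rangle>0$ on it. Since $-\Psi$ is a subgradient of the convex objective in the coordinates $\vartheta$, every minimiser lies inside this circle. Taking first coordinates,
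$$\Big|\hat Q_{\alpha,b}(t)-Q_\alpha(t)-(\nu f_0)^{-1}\sum_i\mathcal K_ie_i(\alpha)\Big|\le C_2\eta .$$
Summation by parts and (17) now give (18). ∎

## 7. Sharpness

**The exponent $1/p$ is optimal for every $p>2$.** Let $U_j$ and $\ell_j$, $j\in\mathbb Z$, be independent. Take $U_j$ uniform on $[0,1]$, and $\ell_j$ integer-valued with $P(\ell_j\ge k)=k^{-p}$ for $k\ge1$. Put $X_i=U_j$, where $j$ is the smallest index with $i\in[j,j+\ell_j)$.

This sequence is stationary with uniform marginals. Resampling $(U_j,\ell_j)_{j\le0}$ changes $(X_i)_{i\ge k}$ only if an old or a new interval starting at some $j\le0$ reaches $k$. Hence $\beta(k)=O(k^{1-p})$.

Call $j$ *free* if no earlier interval contains it. This event is determined by the past and has probability $\prod_{k\ge2}(1-k^{-p})>0$. By the ergodic theorem, free indices have positive density, so
$$\sum_{j\ge1,\ j\text{ free}}P(\ell_j\ge j^{1/p})=\infty\quad\text{almost surely}.$$
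By Lévy's conditional Borel–Cantelli lemma, infinitely many free $j$ have $\ell_j\ge j^{1/p}$. For each of them, $R(2j,\cdot)$ has a jump of size at least $j^{1/p}$. The Kiefer process is continuous in $x$, so every coupling satisfies
$$\limsup_{n\to\infty}n^{-1/p}\sup_x|R(n,x)-\mathbb K(n,x)|>0\quad\text{almost surely}.$$

**The logarithmic exponent must grow linearly in $d$.** For i.i.d. uniform points in $[0,1]^d$, Beck [2] showed that the error is at least of order $(\log n)^{(d-1)/2}$. Theorem 1 gives $(\log n)^{d+17}$. The exact exponent is not determined here.
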